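\documentclass[leqno,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{claim}[lemma]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{ex}[lemma]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\medskip\noindent\textit{#1}}

\title{\bf The anisotropic Calder\'on problem for piecewise smooth conductivities with unknown Lipschitz interfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a conducting body $\Omega\subset\R^n$, $n\geq3$, whose anisotropic conductivity is smooth in each cell of an unknown partition with Lipschitz interfaces. We prove that the Neumann-to-Dirichlet map on an arbitrary open portion $\Sigma$ of $\partial\Omega$ determines the conductivity up to a bi-Lipschitz change of variables which fixes $\Sigma$. No analyticity or other structure is assumed in the cells. As a consequence, piecewise constant conductivities with unknown, nowhere flat interfaces are determined exactly.
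\end{abstract}

\section{Introduction}

The electrostatic potential in a body $\Omega\subset\R^n$ with conductivity $\sigma$, a symmetric positive definite matrix field, satisfies
\begin{equation}\label{eq}
\dv(\sigma\nabla u)=0\qquad\text{in }\Omega .
\end{equation}
Calder\'on's problem \cite{C} is to recover $\sigma$ from boundary measurements of voltage and current. In the direct-current resistivity method of geophysics, currents are injected and voltages are read on a portion $\Sigma$ of the surface, so that the datum is the local Neumann-to-Dirichlet (N-D) map. The ground is anisotropic, its conductivity jumps from one formation to the next, and the interfaces are among the unknowns. This paper treats the uniqueness question with all these features present.

As Tartar observed, a change of variables $\Psi$ which fixes $\Sigma$ transforms $\sigma$ into a conductivity
\begin{equation}\label{push}
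\Psi_*\sigma=\frac{D\Psi\,\sigma\,D\Psi^T}{|\det D\Psi|}\circ\Psi^{-1}
\end{equation}
with the same data. One line of research asks whether this is the only obstruction. In the plane, with full data, it is, even for bounded measurable conductivities \cite{ALP}. For $n\geq3$ the answer was long known only in special cases, notably the real-analytic one \cite{LeU,LaU,LLS}. A recent preprint of OpenAI \cite{OA} gives a positive answer for all smooth metrics, with local Dirichlet-to-Neumann data; see also \cite{CO}. Some regularity is needed, since uniqueness fails for bounded measurable conductivities in dimension three \cite{OA2}.

Discontinuous conductivities in dimension $n\geq3$ have been studied along a second line, in which structural assumptions remove the gauge \eqref{push}. Piecewise analytic isotropic conductivities go back to Kohn and Vogelius \cite{KV}. Alessandrini, de Hoop and Gaburro \cite{AdHG}, whose paper is our starting point, proved uniqueness for piecewise constant matrices on a known partition with curved interfaces. They also showed that a flat boundary can destroy uniqueness. Layered media with unknown curved interfaces were treated in \cite{AdHGS}, and piecewise polynomial matrices on known partitions with many flat faces in \cite{Ca}. In these anisotropic results the conductivity in each cell depends on finitely many parameters.

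Here we prove, in Theorem \ref{main}, that \eqref{push} is the only obstruction in the whole class of piecewise smooth anisotropic conductivities. The partition is unknown, and the interfaces are only Lipschitz and may be flat. Near edges and junctions the conductivity need only be bounded and elliptic.

Let us describe the proof. As in \cite{LaU,LLS,OA}, points of the two bodies are matched when the potentials generated by exterior sources take the same values at them. We enlarge the region where this matching is a change of variables, and two local results are needed to do so.

The first, Theorem \ref{smooth}, crosses a point near which both conductivities are smooth. It is a version of the local extension theorem of \cite{OA}. That theorem is stated for smooth compact manifolds and cannot be quoted when the medium is discontinuous elsewhere, so we give a complete proof of the version we need. We take from \cite{OA} the following plan: continue a mixed Green kernel by a common-basis expansion, use it to transfer solutions from one medium to the other over a thin tube around the diagonal, and shrink the tube, gaining the square of its radius from harmonic coordinates. The central estimate is different. In place of the analysis on moving spheres in \cite{OA}, we prove a weighted $L^2$ estimate of the type of \cite{H65} on the product of two copies of a negatively curved conformal metric (Proposition \ref{hartogs}). The curvature plays the same role as in \cite{GK}.

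The second result, Theorem \ref{interface}, crosses a Lipschitz interface. Boundary determination to all orders \cite{LeU} is not available there. We use instead the idea of \cite{AdHG} that different tangent planes reveal different parts of the metric, and show that a nowhere smooth interface forces the two metrics to agree on it to infinite order. The delicate case is an interface which oscillates between two directions. It is excluded by the monotonicity formula of \cite{ACF}.

The paper is arranged as follows. Section 2 contains the assumptions and the main result, and section 3 some facts on the Neumann kernel. The weighted estimate is proved in section 4, the two local results in sections 5 and 6, and Theorem \ref{main} in section 7.

\section{Main result}

\subsection{Notation and definitions}

Throughout, $n\geq3$ and all functions are real. We write $x=(x',x_n)$ for points of $\R^n$, and $B_r(x)$ for balls, with $B_r=B_r(0)$. Smooth means $C^\infty$. A \emph{conductivity} is a bounded measurable symmetric matrix field which is uniformly positive definite. The associated metric is
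\[
g=(\det\sigma)^{\frac1{n-2}}\sigma^{-1}.
\]
Equation \eqref{eq} reads $\Delta_gu=0$, and $\Psi_*\sigma_1=\sigma_2$ is equivalent to $\Psi^*g_2=g_1$.

\begin{definition}
Let $\psi,\psi'\in H^{-1/2}(\partial\Omega)$ have zero mean and compact support in $\Sigma$. Let $u\in H^1(\Omega)$ solve \eqref{eq} with $\sigma\nabla u\cdot\nu=\psi$ on $\partial\Omega$. The local N-D map is defined by $\langle\psi',\mathcal N^\Sigma_\sigma\psi\rangle=\langle\psi',u\rangle$.
\end{definition}

\subsection{The a-priori assumptions}

We assume that $\Omega\subset\R^n$ is a bounded Lipschitz domain and that $\Sigma\subset\partial\Omega$ is open and non-empty.

\begin{definition}\label{pws}
A conductivity $\sigma$ is \emph{piecewise smooth} if there is a closed set $Z\subset\overline\Omega$, with $\mathcal H^{n-1}(Z)=0$, such that:
\begin{enumerate}
\item every point of $\Omega\setminus Z$ has a neighbourhood in which either $\sigma$ is smooth, or there is a Lipschitz graph on each side of which $\sigma$ is the restriction of a smooth matrix field;
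\item near every point of $\Sigma\setminus Z$, $\sigma$ is the restriction of a smooth matrix field.
\end{enumerate}
\end{definition}

\begin{remark}\label{partition}
The main example is $\sigma=\sum_{j=1}^JA_j\chi_{D_j}$, where the $D_j$ are disjoint Lipschitz domains with $\overline\Omega=\bigcup\overline{D_j}$, and $A_j\in C^\infty(\overline{D_j})$. Let $Z$ consist of the points which lie in at least three of the sets $\overline{D_j}$, $\R^n\setminus\Omega$. A Lipschitz domain has density $\frac12$ at $\mathcal H^{n-1}$-almost every boundary point, so $\mathcal H^{n-1}(Z)=0$.
\end{remark}

Our main result is the following. The two conductivities may have different interfaces and different sets $Z$.

\begin{theorem}\label{main}
Let $\sigma_1,\sigma_2$ be piecewise smooth conductivities in $\Omega$. Then
\[
\mathcal N^\Sigma_{\sigma_1}=\mathcal N^\Sigma_{\sigma_2}
\]
if and only if there is a bi-Lipschitz homeomorphism $\Psi$ of $\overline\Omega$, equal to the identity on $\Sigma$, such that $\sigma_2=\Psi_*\sigma_1$ almost everywhere.
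\end{theorem}

A hypersurface is \emph{nowhere flat} if none of its open pieces lies in a hyperplane.

\begin{corollary}\label{cor}
Let $\sigma_1,\sigma_2$ be as in Remark \ref{partition}, with constant matrices $A_j$, on two possibly different partitions. Suppose that the interfaces of both partitions, and some open portion of $\Sigma$, are nowhere flat. If $\mathcal N^\Sigma_{\sigma_1}=\mathcal N^\Sigma_{\sigma_2}$, then $\sigma_1=\sigma_2$.
\end{corollary}

\section{The Neumann kernel}

A \emph{medium} consists of a bounded Lipschitz domain $\Omega_0$, a conductivity $\sigma$, and a bounded function $q\geq0$ which is not zero almost everywhere. The form
\[
a(u,\varphi)=\int_{\Omega_0}\sigma\nabla u\cdot\nabla\varphi+qu\varphi
\]
is coercive on $H^1(\Omega_0)$. We denote by $Nf$ the solution of $a(u,\cdot)=f$. The kernel $N(x,y)$ is symmetric, is continuous on $\overline{\Omega_0}\times\overline{\Omega_0}$ off the diagonal, and satisfies
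\begin{equation}\label{bounds}
C^{-1}|x-y|^{2-n}\leq N(x,y)\leq C|x-y|^{2-n}.
\end{equation}
These are the estimates of \cite{LSW}, which extend to the boundary by reflection; see also \cite{KP}.

A \emph{chart} is a bi-Lipschitz map from a ball into $\Omega_0\setminus\supp q$. In a chart we read $\sigma$ by \eqref{push} and $N$ by composition. If $f$ is supported in a smaller ball of the chart, the maximum principle bounds $|Nf|$ outside that ball by its maximum on the boundary sphere.

\begin{definition}
Two media, with charts defined on the same ball, \emph{agree on} an open subset $W$ of it if $\sigma_1=\sigma_2$ in $W$ and $N_1=N_2$ in $W\times W$.
\end{definition}

\begin{lemma}\label{change}
If two media agree on $W$, they still do so after their common conductivity $\sigma$ in $W$ is replaced by any other conductivity $\tilde\sigma$.
\end{lemma}

\begin{proof}
Let $f\in C_0^\infty(W)$ and let $u=\tilde N_1f$ be the solution in the first modified medium. Then $u=N_1(f+\dv X)$, where $X=\chi_W(\tilde\sigma-\sigma)\nabla u$. Approximating $X$ in $L^2$ by fields in $C_0^\infty(W)$, we see that $u'=N_2(f+\dv X)$ equals $u$ in $W$. Hence $X=\chi_W(\tilde\sigma-\sigma)\nabla u'$, which means that $u'=\tilde N_2f$.
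\end{proof}

\begin{lemma}\label{ucp}
Let $O$ be a connected open set at each point of which condition 1 of Definition \ref{pws} holds. A solution of $\dv(\sigma\nabla u)=qu$ in $O$ which vanishes in a ball vanishes in $O$.
\end{lemma}

\begin{proof}
This is classical where $\sigma$ is smooth. If $u$ vanishes on one side of an interface, then near the interface $u$ solves the equation with the smooth coefficient of the other side.
\end{proof}

We shall often use that a closed $\mathcal H^{n-1}$-null set does not disconnect a domain.

\begin{lemma}\label{isometry}
Let $\Psi$ be bi-Lipschitz on a bounded Lipschitz domain $O$, with $\Psi_*\sigma_1=\sigma_2$. Suppose that $\sigma_1|_O$ and $\sigma_2|_{\Psi(O)}$ extend smoothly to neighbourhoods of the closures. Then, near each point of $\overline O$, $\Psi$ extends to a smooth diffeomorphism.
\end{lemma}

\begin{proof}
Composing $\Psi$ with $g_2$-harmonic coordinates gives $g_1$-harmonic functions, so $\Psi$ is smooth in $O$. The transformation law of the Christoffel symbols expresses $D^2\Psi$ as a smooth function of $(x,\Psi,D\Psi)$. Thus all derivatives of $\Psi$ are bounded, and $\Psi$ extends smoothly. Its differential is invertible since $\Psi^*g_2=g_1$.
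\end{proof}

The next lemma transfers solutions from one medium to the other. The use of a common basis comes from the theory of separately harmonic functions, and was introduced in this problem in \cite{OA}.

\begin{lemma}\label{transfer}
Suppose that $\sigma_1,\sigma_2$ are smooth near $0$, with $\sigma_1(0)=I$, and that the media agree on a ball $W$ with outer normal $e_n$ at $0\in\partial W$. Let $0<\varrho<1$, and replace $\sigma_i(x)$ by $\sigma_i(hx)$ and $W$ by $h^{-1}W$. If $h$ is small enough, there is a smooth kernel $T(x,z)$, defined for $|x|<3$ and supported in $|z-x|\leq\varrho$, with the following property. If $\Delta_{g_1}u=0$, then
\[
Tu(x)=\int T(x,z)u(z)\,dV_{g_1}(z)
\]
satisfies $\Delta_{g_2}Tu=0$, and $Tu=u$ in $W$, at all $x\in B_3$ for which $\overline{B_\varrho(x)}$ lies in the domain of $u$.
\end{lemma}

\begin{proof}
As $h\to0$, the conductivities tend to $I$ in $C^\infty_{loc}$ and $W$ exhausts $\{x_n<0\}$. We use Hadamard's three-sphere inequality on fixed annuli. For conductivities close enough to $I$ it holds with arbitrarily thin shells in place of the outer and inner spheres, and with an arbitrarily small loss in the exponent. This follows in the usual way from Carleman's estimate \cite[Chapter VIII]{H63}, because the weights $\pm\log|x|+\delta(\log|x|)^2$, with $\delta>0$ small, are strongly pseudoconvex for the Laplacian and hence for nearby operators.

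\step{Step 1.} Fix $\delta>0$ and $c=(c',-10)$ with $|c'|\leq1$. We construct, for small $h$, a smooth function $K_c^+(x,z)$ on
\[
U_c^+=\{5<|x-c|<20,\ \ |z-c|<|x-c|^{1-\delta}\},
\]
which is $g_2$-harmonic in $x$ and $g_1$-harmonic in $z$, and equals $N_2(x,z)$ for $|z-c|<1$.

In this step we move the origin to $c$. Let $\ell$ be large and fixed before $h$. The $g_1$-harmonic functions in $L^2(B_\ell)$ have an orthonormal basis $u_j$ which is orthogonal in $L^2(B_1)$. Write $\|u_j\|_{L^2(B_1)}=e^{-\mu_j}$. By interior regularity these norms decay faster than any power of $j$, so $\sum e^{-t\mu_j}<\infty$ for every $t>0$. Put $f_j=e^{\mu_j}u_j\chi_{B_1}$. By Runge approximation,
\begin{equation}\label{series}
N_2(x,z)=\sum_je^{\mu_j}\,(N_2f_j)(x)\,u_j(z)\qquad(|x|>5,\ |z|<1).
\end{equation}

Constants may now depend on $\ell$ and $h$, but not on $j$. Let $m(t)$ be the maximum of $|N_2f_j|$ on $|x|=t$. It is nonincreasing, and bounded in $j$, for $t>1$. For $|x|\geq2\ell$ the function $N_1(x,\cdot)$ is harmonic in $B_\ell$, so $|N_1f_j(x)|\leq Ce^{-\mu_j}$. Since $N_2f_j=N_1f_j$ in $W$, propagation of smallness \cite{ARRV} in $\{\ell<|x|<4\ell\}$ gives
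\[
m(2\ell)\leq Ce^{-\theta\mu_j}m(\ell)^{1-\theta},
\]
with $\theta>0$ depending only on $n$. The three-sphere inequality gives $m(\ell)\leq Cm(2\ell)^{1-1/\log\ell}$. Therefore $m(2\ell)\leq Ce^{-(1-C_n/\log\ell)\mu_j}$. If $\ell$ is large and then $h$ is small, two more applications of the three-sphere inequality give, for $2\leq t\leq20$,
\[
m(t)\leq Ct^{-(1-\delta/3)\mu_j/\log\ell},\qquad
\sup_{B_t}|u_j|\leq Ce^{-\mu_j}t^{(1+\delta/3)\mu_j/\log\ell}.
\]
So the series \eqref{series} converges locally uniformly in $U_c^+$, and defines $K_c^+$.

\step{Step 2.} Exchanging the two media and the two variables, we obtain a function $K_c^-$, again $g_2$-harmonic in $x$ and $g_1$-harmonic in $z$, on the set $U_c^-=\{(x,z):(z,x)\in U_c^+\}$. By unique continuation from $B_1(c)$, each $K_c^\pm$ equals $N_2$ when $z\in W$, and $N_1$ when $x\in W$.

For distinct $x,z\in\overline{B_4}$ there is a centre $c$ as above with $|x-c|\neq|z-c|$. By compactness, if $\delta$ is small, finitely many sets $U_c^\pm$ cover $\{x,z\in\overline{B_4},\ |x-z|\geq\varrho/4\}$. The corresponding functions agree on overlaps. Indeed, for fixed $x$, the $z$-sections of $U_c^+$ and $U_{\tilde c}^\pm$ intersect in a convex set, or in a ball minus a closed ball. This intersection is connected and, if non-empty, meets the plane $z_n=-10$ and hence $W$. Two sets with the minus sign are treated by fixing $z$. We obtain a single function $K$.

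Let $\vartheta(z-x)$ be a cut-off which equals $1$ for $|z-x|\leq\varrho/2$ and $0$ for $|z-x|\geq3\varrho/4$. Put $T=\Delta_{g_1,z}((\vartheta-1)K)$, extended by zero. By Green's formula $Tu$ does not depend on the cut-off, which may thus be taken locally independent of $x$. Hence $\Delta_{g_2}Tu=0$. For $x\in W$ we have $K=N_1$, so $Tu(x)=u(x)$.
\end{proof}

\section{A weighted estimate on the product}

In this section $(B,G)$ is a complete simply connected Riemannian manifold of dimension $n$, and $d=d(x,z)$ is its distance. We assume that there are smooth positive functions $\eps,\kappa$, a vector field $\xi$ and a number $\alpha\in(0,1)$ such that
\begin{equation}\label{geom}
\begin{gathered}
\sec\leq-\kappa,\qquad \dv\xi-|\xi|^2\geq\kappa,\qquad \inf\kappa>0,\qquad \eps^3\leq\alpha\kappa\leq\alpha\eps^2,\\
|\nabla^j\mathrm{Rm}|\leq C_j\eps^{2+j},\qquad |\xi|\leq C_0\eps,\qquad|\nabla\eps|\leq C_0\eps^2,\qquad|\nabla\kappa|\leq\kappa .
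\end{gathered}
\end{equation}
In particular $\eps\leq\alpha$ and $\eps^4\leq\alpha\kappa$. Let $P=\Delta_G+Q$, with $Q$ smooth and $|Q|\leq C_0\eps^2$. Let $P'$ be a smooth second order operator such that the coefficients of $P'-P$, in normal coordinates on unit balls, are bounded by $\alpha\kappa$ in $C^4$.

\begin{proposition}\label{hartogs}
There are $\alpha_0>0$ and $C$, depending only on $n$ and the $C_j$, such that the following holds for $\alpha\leq\alpha_0$. Let $F_0,E_0\in L^2(B\times B)$ be supported in $\{d\leq3\}$. Suppose that $R=P'_xF_0-P_zE_0$ is smooth, square integrable and supported in $\{d\leq1\}$. Then there are $F,E\in L^2(B\times B)$, supported in $\{d\leq2\}$, with
\[
P'_xF-P_zE=R,\qquad \iint\kappa(x)F^2\leq C\iint R^2,
\]
and $\int(F-F_0)(x,z)u(z)\,dV_G(z)=0$ for almost every $x$ whenever $Pu=0$.
\end{proposition}

\begin{proof}
\textit{Step 1. The weights.} Let $\rho=d^2/2$. Choose smooth nonincreasing functions $\beta_0,\beta_1\geq0$ of $\rho$, equal to $1$ for $d\leq1$, and positive exactly for $d<2$ and for $d<4$ respectively. For $0<\nu\leq1/2$ and a large constant $\lambda$, define on $\mathcal T=\{d<4\}$
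\[
\beta=(1-\nu)\beta_0+\nu\beta_1,\qquad \Theta'=\mu^2=\lambda\beta^{-2},\quad\Theta(0)=0,\qquad\Phi=\Theta(\rho),\qquad w=e^{2\Phi}.
\]
Then $\Theta''\geq0$. For $j\geq1$, $\Theta^{(j+1)}$ vanishes on $\{d\leq1\}$ and
\begin{equation}\label{Theta}
|\Theta^{(j+1)}|\leq C\lambda^{-j/2}\mu^{2+j}.
\end{equation}
Constants $C$ are independent of $\lambda,\nu,\alpha$, while $C_\lambda$ may depend on $\lambda$. We shall fix $\lambda$ first and $\alpha$ afterwards.

The principal part of $P'$ is that of $\Delta_{G'}$ for a metric $G'=G+O(\alpha\kappa)$. We give $\mathcal T$ the metric $G'\oplus G$, and denote by $\Delta_x,\Delta_z$ the Laplacians of the factors. Norms, inner products and adjoints refer to $L^2(\mathcal T,w)$. Put
\begin{gather*}
\mathcal D(F,E)=(P'_xF-P_zE,\ P_z^*F+P_x'^*E),\\
\mathfrak e=\mu(|\nabla F|+|\nabla E|)+\mu^3(|F|+|E|),\qquad\mathcal E=\|\sqrt\kappa\,\mathfrak e\|.
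\end{gather*}
Steps 2--5 prove that
\begin{equation}\label{key}
\mathcal E\leq C_\lambda\|\mathcal D(F,E)\|\qquad\text{for }F,E\in C_0^\infty(\mathcal T).
\end{equation}
Replacing $P'_x,P_z$ by $\Delta_x,\Delta_z$ changes $\mathcal D(F,E)$ by at most $C\sqrt\alpha\,\mathcal E$ in norm, so we make this replacement in those steps.

\step{Step 2. Geometric preliminaries.} Identify $T_zB$ isometrically with $T_xB$ by parallel transport for $G$, corrected by $O(\alpha\kappa)$. The identification has covariant derivatives $O(\eps^2)$. Put $y=\nabla_z\rho$, so that $\nabla_x\rho=-y+O(\alpha\kappa)$. Let $R_y(X,X)$ be $|X\wedge y|^2$ times the sectional curvature of the plane of $X$ and $y$. The Jacobi equation gives
\begin{equation}\label{jacobi}
\rho_{xx}=I-\tfrac13R_y,\qquad\rho_{zz}=I-\tfrac13R_y,\qquad\rho_{xz}=-I-\tfrac16R_y,
\end{equation}
with errors that are $O(\eps^3+\alpha\kappa)=O(\alpha\kappa)$ in $C^2$. Set
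\begin{gather*}
D=\nabla_x+\nabla_z,\qquad\partial=\nabla_x-\nabla_z,\qquad p=\tfrac12(F+E),\qquad m=F-E,\\
J=\nabla_xF+\nabla_zE=Dp+\tfrac12\partial m,\qquad t=\|\mu\,\partial m\|.
\end{gather*}
For $k=1,2$, expand $0\leq\|\mu(\partial m-2k\mu^2my)\|^2$ and integrate by parts, using $\Theta''\geq0$. This gives
\[
t^2\geq\int wm^2\big(4kn\mu^4+(8k-4k^2)\mu^6|y|^2-C\eps^2\mu^6\big).
\]
Hence, with $o(1)\to0$ as $\alpha\to0$ for fixed $\lambda$,
\begin{equation}\label{uncert}
8n\|\mu^2m\|^2\leq(1+o(1))t^2,\qquad\int_{d\geq1}w\mu^6m^2\leq t^2,\qquad\|\mu^3m\|\leq C_\lambda t .
\end{equation}
We call a quantity \emph{negligible} if it is bounded by $C_\lambda\sqrt\alpha\,\mathcal E(\mathcal E+t)$. The $w$-integrals of $\alpha\kappa\,\mathfrak e^2$ and of $\eps^2(\mu^3|m|+\mu|\partial m|)\mathfrak e$ are negligible.

\step{Step 3. The integral identity.} We have $\Delta_z^*=\Delta_z+4\nabla_z\Phi\cdot\nabla_z+2\Delta_z\Phi+4|\nabla_z\Phi|^2$, and similarly for $x$. Commuting and integrating by parts,
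\begin{align*}
\|\Delta_xF\|^2-\|\Delta_x^*F\|^2&=\int w\big\{8\Phi_{xx}(\nabla_xF,\nabla_xF)+8F\,\nabla_x\Delta_x\Phi\cdot\nabla_xF+c_{11}F^2\big\},\\
(\Delta_xF,\Delta_zE)-(\Delta_z^*F,\Delta_x^*E)&=\int w\big\{8\Phi_{xz}(\nabla_xF,\nabla_zE)+4E\,\nabla_x\Delta_z\Phi\cdot\nabla_xF\\
&\qquad\qquad+4F\,\nabla_z\Delta_x\Phi\cdot\nabla_zE+c_{12}FE\big\},
\end{align*}
where
\[
c_{11}=2\Delta_x^2\Phi-8|\Phi_{xx}|^2-8\Ric(\nabla_x\Phi,\nabla_x\Phi),\qquad c_{12}=2\Delta_x\Delta_z\Phi-8|\Phi_{xz}|^2.
\]
The first formula holds also for $E$ and $z$, with a coefficient $c_{22}$. Thus $\|\mathcal D(F,E)\|^2$ is the sum of
\[
\mathcal S=\|\Delta_x^*F\|^2+\|\Delta_z^*F\|^2+\|\Delta_x^*E\|^2+\|\Delta_z^*E\|^2,
\]
of the first formula for $F$ and for $E$, and of $-2$ times the second formula. We estimate the terms according to their order, writing $V=(\nabla_xF,-\nabla_zE)$.

The terms with two derivatives add up to $8\nabla^2\Phi(V,V)$. By \eqref{jacobi}, $\Theta''\geq0$ and $\sec\leq-\kappa$,
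\[
\nabla^2\Phi(V,V)\geq\mu^2|J|^2+\tfrac16\kappa\mu^2|y\wedge\nabla_zE|^2-C\alpha\kappa\,\mathfrak e^2 .
\]

By \eqref{jacobi} and \eqref{Theta}, the $j$-th derivatives of $\Delta_x\Phi-\Delta_z\Phi$ are $O(\alpha\kappa\mu^{3+j})$ for $j\leq2$. So the terms with one derivative add up to $8m\,V\cdot\nabla\Delta_x\Phi$, apart from negligible ones. Moreover $\Delta_x\Phi=A(\rho)+O(\eps^2\mu^3)$, with $A=2\rho\Theta''+n\Theta'$, and the error has gradient $O(\eps^2\mu^4)$. Since $V\cdot\nabla\rho=-y\cdot J+O(\alpha\kappa|V|)$, what remains is $-8mA'\,y\cdot J$. Here $A'$ vanishes for $d\leq1$ and $|A'|\leq C\mu^4/\lambda$.

The terms without derivatives are
\[
c_{12}m^2+(c_{11}-c_{12})F^2+(c_{22}-c_{12})E^2 .
\]
By \eqref{jacobi} and $R_y(y,\cdot)=0$,
\[
|\Phi_{xx}|^2-|\Phi_{xz}|^2=-\mu^4\Ric(y,y)+O(\alpha\kappa\mu^6).
\]
This cancels the Ricci term of $c_{11}$, so $c_{11}-c_{12}=O(\alpha\kappa\mu^6)$. The same holds for $c_{22}-c_{12}$. Finally,
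\[
c_{12}=-8n\mu^4+O(\mu^6/\lambda)\chi_{\{d\geq1\}}+O(\eps^2\mu^6).
\]

Put $\mathcal K=\int w\kappa\mu^2|y\wedge\nabla_zE|^2$. Using \eqref{uncert} we obtain, up to negligible terms,
\begin{equation}\label{lower}
\|\mathcal D(F,E)\|^2\geq\mathcal S+\mathcal K+8\|\mu J\|^2-8n\|\mu^2m\|^2-C\lambda^{-1}t(t+\|\mu J\|).
\end{equation}

\step{Step 4. The negative term.} For any function $\varphi$, the divergence of the vector field $(\partial\varphi,\partial\varphi)$ on $\mathcal T$ equals $(\Delta_x-\Delta_z)\varphi+Y\varphi$, where $Y$ is a vector field which is $O(\eps^2)$ in $C^1$. Also $D\Phi=O(\alpha\kappa\mu^2)$. Take $\varphi=\mu^2m$ and integrate by parts. Up to negligible terms,
\[
((\Delta_x^*-\Delta_z^*)p,\varphi)=-(Dp,\partial\varphi)=(\tfrac12\partial m-J,\ \mu^2\partial m+m\Theta''\partial\rho).
\]
Since $\|(\Delta_x^*-\Delta_z^*)p\|^2\leq\mathcal S$, it follows that
\[
2t^2\leq4t\|\mu J\|+4\sqrt{\mathcal S}\,\|\mu^2m\|+C\lambda^{-1}t(t+\|\mu J\|),
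\]
again up to negligible terms. The first two terms on the right are at most
\[
7\|\mu J\|^2+\tfrac47t^2+\tfrac12\mathcal S+8\|\mu^2m\|^2 .
\]
We insert this in \eqref{lower} and use \eqref{uncert}. Since $2-\frac47-\frac1n-1\geq\frac2{21}$, we can fix $\lambda$ so large that, for small $\alpha$ and an absolute constant $c>0$,
\begin{equation}\label{lower2}
\|\mathcal D(F,E)\|^2\geq c\big(\mathcal S+\mathcal K+\|\mu J\|^2+t^2\big)-C_\lambda\sqrt\alpha\,\mathcal E^2 .
\end{equation}

\step{Step 5. The bound for $\mathcal E$.} Let $\theta(\rho)\geq0$ be a cut-off equal to $1$ for $d\leq1$ and to $0$ for $d\geq3/2$. The vector field $(\xi(x),\xi(x))$ has divergence $\dv\xi+O(\alpha\kappa)$, and its action on $\rho$ is $O(\alpha\kappa)$. Expanding $0\leq\int\theta|Dp+p\xi|^2$ and using \eqref{geom}, we get $\int\theta\kappa p^2\leq\int\theta|Dp|^2+C\alpha\mathcal E^2$. Therefore
\begin{equation}\label{core}
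\int_{d\leq1}\kappa E^2\leq C_\lambda\big(\|\mu J\|^2+t^2+\alpha\mathcal E^2\big).
\end{equation}

Next fix $x$ and put $U=wE$, so that $\Delta_zU=w\Delta_z^*E$. In the next two formulas all derivatives and integrals are in $z$. Rellich's identity for the field $w^{-1}y$ reads
\[
\int w^{-1}\mu^2\big(|y|^2|\nabla U|^2-2|y\wedge\nabla U|^2\big)=\int w^{-1}\big(\Delta U\;y\cdot\nabla U+O(|\nabla U|^2)\big).
\]
Expanding $0\leq\int w^{-1}\mu^2|\nabla U-U\nabla\Phi|^2$ gives
\[
\int w^{-1}\mu^2|\nabla U|^2\geq\int w^{-1}\big(\mu^6|y|^2-\dv(\mu^4y)\big)U^2 .
\]
For large $\lambda$, the term $O(|\nabla U|^2)$ is absorbed on $\{d\geq1/2\}$, and the last bracket is at least $\mu^6/2$ on $\{d\geq1\}$. On $\{d\leq1/2\}$ we bound $\nabla U$ by the interior elliptic estimate. Note that $y\wedge\nabla U=w\,y\wedge\nabla E$. Multiplying by $\kappa(x)$ and integrating in $x$, we find
\[
\int w\kappa\mu^6E^2\leq C_\lambda\Big(\mathcal K+\mathcal S+\int_{d\leq1}\kappa E^2\Big).
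\]
The function $F=E+m$ is then controlled by \eqref{uncert}. The full gradients of $F$ and $E$ are controlled by pairing $(\Delta_x^*+\Delta_z^*)F$ with $\kappa\mu^2F$, and likewise for $E$. With \eqref{core} this gives
\[
\mathcal E^2\leq C_\lambda\big(\mathcal S+\mathcal K+\|\mu J\|^2+t^2+\alpha\mathcal E^2\big).
\]
For small $\alpha$, this and \eqref{lower2} prove \eqref{key}.

\step{Step 6. Conclusion.} Subtract from $(F_0,E_0)$ its orthogonal projection on the closure of $\{(P_z\varphi,P'_x\varphi):\varphi\in C_0^\infty(\mathcal T)\}$, and call the result $\mathbf U_\nu$. Since $P'_x$ and $P_z$ commute, $\mathcal D\mathbf U_\nu=(R,0)$ in $\mathcal T$. The subtraction does not change the integral of the first component against a solution of $Pu=0$.

We check that \eqref{key} holds for $\mathbf U_\nu$. The system $\mathcal D$ is elliptic, and $w$ and $\mu$ vary by bounded factors on balls of radius $c\mu^{-2}$. Hence $\mathbf U_\nu$ is smooth and $\mu^{-2j}\nabla^j\mathbf U_\nu\in L^2(\mathcal T,w)$ for $j\leq2$. Let $\chi_\eta=(\beta/(\beta+\eta))^{20}$. Then $\chi_\eta\mathbf U_\nu$ can be cut off near $\partial\mathcal T$ and at infinity with errors tending to zero, so \eqref{key} holds for it. Since $|\nabla\beta|^2\leq C\beta$, we have
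\[
|\nabla\chi_\eta|\leq C\sqrt\eta\,\mu\chi_\eta,\qquad|\nabla^2\chi_\eta|\leq C\eta\mu^2\chi_\eta .
\]
The norm of $[\mathcal D,\chi_\eta]\mathbf U_\nu$ is therefore at most $C(\eta/\inf\kappa)^{1/2}$ times the quantity $\mathcal E$ of $\chi_\eta\mathbf U_\nu$, and it can be absorbed. Letting $\eta\to0$,
\[
\int w\kappa|\mathbf U_\nu|^2\leq C_\lambda\int R^2,
\]
because $w\leq e^\lambda$ on the support of $R$. As $\nu\to0$, we have $w\geq1$ everywhere and $w\to\infty$ on $\{d>2\}$. A weak $L^2$ limit of $\mathbf U_\nu$ has all the required properties.
\end{proof}

\section{Continuation where the conductivities are smooth}

\begin{theorem}\label{smooth}
Suppose that two media agree on a ball $W$ with $0\in\partial W$, and that $\sigma_1,\sigma_2$ are smooth near $0$. Then there is a diffeomorphism $\Psi$ between neighbourhoods of $0$ with $\Psi_*\sigma_1=\sigma_2$, which is the identity on an open subset of $W$ having $0$ in its closure.
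\end{theorem}

\begin{proof}
\textit{Step 1. Normalizations.} We use $g_1$-harmonic coordinates with $\sigma_1(0)=I$, and shrink $W$ to a ball with outer normal $e_n$ at $0$. Lemma \ref{transfer}, applied to the coordinate functions, gives $g_2$-harmonic functions which coincide with them in $W$ near $0$. We take these as new coordinates for the second medium. The coordinates are now harmonic for both metrics, and we shall prove that $\sigma_1=\sigma_2$ near $0$.

Put $L=\Delta_{g_1}$. Let $L'=L+M$ be the positive multiple of $\Delta_{g_2}$ for which $M=M^{ij}\partial_i\partial_j$ has zero $g_1$-trace. Then $M=0$ in $W$. It suffices to show that $M=0$ near $0$. Indeed, $\sigma_2$ is then a scalar multiple of $\sigma_1$, and the factor is constant because both matrices are divergence free.

Fix finitely many solutions $u^l$ of $Lu=0$ near $0$ whose Hessians at $0$ span the trace free matrices. Near $0$, the coefficients of $M$ are linear combinations of the functions $Mu^l$, with smooth coefficients.

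We dilate as in Lemma \ref{transfer}. Then, as in \cite{DKSU}, we make the unknown side convex: we invert in the sphere $\partial B_1(-e_n)$, and apply the map $x\mapsto-\frac32x$. The ball $B_2(-2e_n)\subset W$ becomes the exterior of $\overline{B_1(e_n)}$. From now on we work near the closure of $B=B_{1/2}$, and $W$ stands for $B\setminus\overline{B_1(e_n)}$. The function $\tau=4x_n-|x|^2$ is strictly concave, and $\tau\geq|x|^2$ on $B\setminus W$.

Fix $\chi\in C_0^\infty(B_{2/5})$ equal to $1$ on $B_{1/4}$. Multiply $M$ by a fixed function in $C_0^\infty(B)$ equal to $1$ on $B_{2/5}$, and keep the notation $M$, $L'$. Let $|M|_4(x)$ be the size at $x$ of the coefficients of $M$ and of their derivatives up to order four. Given $\varrho,\eta>0$, the following holds if $h$ is small.
\begin{enumerate}
\item[(a)] The metric $g_1$ is a fixed smooth multiple of a metric $g$ which tends to the Euclidean one in $C^\infty$ as $h\to0$.
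\item[(b)] $|M|_4\leq\eta\tau_+^5$. This is because $M$ vanishes in $W$, and to infinite order at $0$.
\item[(c)] For $u$ with $Lu=0$ near $\overline B$, the function $v=Tu-u$ vanishes in $W$ and satisfies $L'v=-Mu$ in $B_{2/5}$. The kernel of $T$ is supported in $|z-x|\leq\varrho$.
\end{enumerate}
By unique continuation, $v=0$ when $u$ is constant or is one of the harmonic coordinates.

\step{Step 2. A family of negatively curved metrics.} Let $a>0$, $0<t_0<1/100$ and $k\geq1$. Put $b_k(t)=k^{-1}\log(1+e^{kt})$, $\zeta=1-4|x|^2$, and define on $B$
\begin{gather*}
r=a\,b_k(\tau-t_0)^2\,\zeta,\qquad\psi=-\log r,\qquad G=r^{-2}g,\\
s=1+(\log b_k)'(\tau-t_0),\qquad\eps=r(s+1/\zeta),\qquad\kappa=c_0\eps^2/s .
\end{gather*}
The metric $G$ is complete. We have $b_k(t)\geq t_+$, and $b_k(t)\to t_+$ as $k\to\infty$. The function $\log b_k$ is concave, $0<(\log b_k)'\leq1/b_k$, and $|(\log b_k)^{(j)}|\leq C_j((\log b_k)')^j$. Consequently
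\[
|\nabla^j\psi|\leq C_j(s+1/\zeta)^j,\qquad\eps s\leq Ca,\qquad\kappa\geq c_0r^2,\qquad\inf_B\kappa>0 .
\]

The curvature of $G$ on a plane $\Pi$ is
\[
r^2\big(\sec_g(\Pi)-\operatorname{tr}_\Pi\nabla_g^2\psi-|\nabla^\perp\psi|^2\big),
\]
where $\perp$ denotes the component orthogonal to $\Pi$. Let $\psi_0=-\log\zeta$. The Euclidean Hessian of $\psi$ is at least $c(s+1/\zeta)I+d\psi_0\otimes d\psi_0$. For small $h$ the same is true of $\nabla_g^2\psi$, with a smaller $c$. Also, for $0<\theta\leq1$,
\[
|\nabla^\perp\psi|^2\geq\theta\big(\tfrac12|\nabla^\perp\psi_0|^2-Cs^2\big).
\]
Taking for $\theta$ a small multiple of $1/s$, we see that the curvature is at most $-cr^2(s+\zeta^{-2}/s)$. This is at most $-\kappa$ if $c_0$ is small. For $\xi=\nabla_G\psi$,
\[
\dv_G\xi-|\xi|_G^2=r^2\big(\Delta_g\psi+(n-3)|\nabla\psi|_g^2\big)\geq\kappa .
\]
Thus \eqref{geom} holds with $\alpha=Ca$, and with constants independent of $a,k,t_0,h$.

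Write $G=e^{2\omega}g_1$, and let $P,P'$ be obtained from $L,L'$ by
\[
P=e^{-\frac{n+2}2\omega}Le^{\frac{n-2}2\omega},\qquad P'=e^{-\frac{n+2}2\omega}L'e^{\frac{n-2}2\omega}.
\]
Then $P=\Delta_G+Q$ with $|Q|\leq C\eps^2$. If
\begin{equation}\label{Msmall}
|M|_4\leq r^{9/4}\qquad\text{in }B,
\end{equation}
then $P'$ satisfies the assumption of section 4 with $\alpha=Ca^{1/4}$. We fix $a$ so small that Proposition \ref{hartogs} applies.

On the support of $M$ we have $r\geq ca(\tau-t_0)_+^2$, and $r\geq ca$ when $k=1$. By (b) we can choose $\eta$ so that \eqref{Msmall} holds for $k=1$, and so that
\begin{equation}\label{far}
|M|_4\leq\tfrac12r^{9/4}\quad\text{on }\{\tau\geq2t_0\},\qquad\text{for all }k,t_0 .
\end{equation}
We take $\varrho$ to be a small multiple of $a$, and fix $h$. From now on constants may depend on $a$ and $h$, but not on $k$ or $t_0$.

\step{Step 3. Kernels.} We say that a kernel $A(x,z)$ \emph{represents} the map $u\mapsto\int A(\cdot,z)u(z)\,dV_{g_1}(z)$, defined on solutions of $Lu=0$ near $\overline B$. Let $d$ be the distance of $G$.

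Suppose that a smooth kernel $A$, compactly supported in $\{d\leq t\}$, represents zero. Then $A=L_zE$ for a smooth kernel $E$ which is also compactly supported in $\{d\leq t\}$. Indeed, $E=-\int N_1(z,z')A(x,z')\,dV_{g_1}(z')$ vanishes for $z$ just outside $\overline B$, and hence for $d>t$ by unique continuation.

The identity map is represented by $L_z((\vartheta-1)N_1)$, for any cut-off $\vartheta$ equal to $1$ near the diagonal. Taking for $\vartheta$ a fixed function of $d$, we obtain such a kernel $I_k$, supported in $\{d\leq1\}$, whose $j$-th derivatives are $O(r^{-n-j})$. Taking $\vartheta$ at the fixed scale $\varrho$ and using (c), we represent $u\mapsto v$ by a fixed smooth kernel $F^0$ supported in $|z-x|\leq\varrho$.

Let $\chi_1(x)$ be a cut-off equal to $1$ on $\{\tau\geq1/16\}$ and supported in $\{\tau>1/20\}$. The points of $\supp\nabla\chi$ where $\chi_1\neq1$ lie in $W$, where $v=0$. Therefore
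\[
R_k=-\chi M_xI_k+\chi_1[L'_x,\chi]F^0
\]
represents $u\mapsto L'(\chi v)$. On $\supp\chi\cap\supp\chi_1$ we have $ca\leq r\leq Ca$, so $R_k$ is supported in $\{d\leq1\}$ by the choice of $\varrho$.

Given kernels $F,E,R$, put $\omega_x=\omega(x)$, $\omega_z=\omega(z)$ and
\[
\tilde F=e^{-\frac{n-2}2\omega_x-\frac{n+2}2\omega_z}F,\qquad\tilde E=e^{-\frac{n+2}2\omega_x-\frac{n-2}2\omega_z}E,\qquad\tilde R=e^{-\frac{n+2}2(\omega_x+\omega_z)}R .
\]
Then $L'_xF-L_zE=R$ is equivalent to $P'_x\tilde F-P_z\tilde E=\tilde R$. Consider the following statement.

\medskip\noindent
$(H_k)$\quad The bound \eqref{Msmall} holds. There are kernels $F,E$, supported in $\{d\leq3\}$ and with $\tilde F,\tilde E\in L^2(G\oplus G)$, such that $F$ represents $u\mapsto\chi v$ and $L'_xF-L_zE=R_k$.
\medskip

Statement $(H_1)$ is true: take $F=\chi F^0$, and note that $L'_xF-R_1$ represents zero.

\step{Step 4. Improvement of $(H_k)$.} Assume $(H_k)$. By Proposition \ref{hartogs} we may replace $F,E$ by kernels supported in $\{d\leq2\}$, with
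\[
\int_Br^2\|\tilde F(x,\cdot)\|^2_{L^2(G)}\,r^{-n}dx\leq C\|\tilde R_k\|^2\leq C+C\int_B|M|_4^2\,r^{-n}dx .
\]
The kernel $F$ annihilates constants and the harmonic coordinates. Subtracting from $u^l$ its first order Taylor polynomial at $x$ in those coordinates, we get $|\chi v^l(x)|\leq Cr^2\|\tilde F(x,\cdot)\|_{L^2(G)}$, where $v^l=Tu^l-u^l$. Hence the finite quantity $A=\sum_l\int_{B_{1/4}}(v^l)^2r^{-n-2}dx$ satisfies
\begin{equation}\label{A}
A\leq C+C\int_B|M|_4^2\,r^{-n}dx .
\end{equation}

Let $r_1$ be small, and let $x\in\supp M$ with $r(x)\leq r_1$. Then $|x|^2\leq\tau(x)\leq1/64$. Put $\ell=r(x)^{1/(36+3n)}$. On the ball $B'=B_\ell(x-2\ell e_n)\subset B_{1/4}$ we have $\tau\leq\tau(x)$, so $r\leq Cr(x)$ there. The $v^l$ are fixed smooth functions. Taylor's formula and the equivalence of norms on polynomials give, for $j\leq6$ and every $J$,
\[
|\nabla^jv^l(x)|\leq C_J\big(\ell^{-6-n/2}\|v^l\|_{L^2(B')}+\ell^J\big).
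\]
Since $Mu^l=-L'v^l$, it follows that
\begin{equation}\label{gain}
|M|_4(x)\leq C\,r(x)^{\frac{n+2}2-\frac16}(1+A^{1/2}).
\end{equation}
The set $\{r\leq r_1\}$ thus contributes at most $Cr_1^{5/3}(1+A)$ to \eqref{A}. We fix $r_1$ so that this term is absorbed, and obtain $A\leq C$.

As $n\geq3$, \eqref{gain} now gives $|M|_4\leq Cr^{7/3}$ on $\{r\leq r_1\}$. So there is $r_*>0$, independent of $k$ and $t_0$, such that $|M|_4\leq\frac12r^{9/4}$ on $\{r\leq r_*\}$. We fix $t_0$ with $\eta(2t_0)^5\leq\frac12r_*^{9/4}$. By (b) and \eqref{far}, the bound $|M|_4\leq\frac12r^{9/4}$ then holds in all of $B$.

We have improved both the bound \eqref{Msmall} and the support of the kernels. The ratio of the functions $r$ for two values $k,k'$ is uniformly close to $1$ when $k'$ is close to $k$, and $R_k-R_{k'}$ represents zero. Hence $(H_k)$ implies $(H_{k'})$ for $k'$ in an interval about $k$ whose length is locally bounded below. So $(H_k)$ holds for all $k\geq1$. As $k\to\infty$, $r\to0$ on the neighbourhood $\{\tau<t_0\}$ of $0$, and \eqref{Msmall} gives $M=0$ there.
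\end{proof}

\section{Continuation across a Lipschitz interface}

\begin{theorem}\label{interface}
Let the Lipschitz graph $\Gamma=\{x_n=\varphi(x')\}$ divide a neighbourhood of $0\in\Gamma$ into $D=\{x_n>\varphi\}$ and $W=\{x_n<\varphi\}$. Suppose that two media agree on $W$, and that $\sigma_i|_D$ are restrictions of smooth conductivities $\bar\sigma_i$. Then there are points of $\Gamma$, arbitrarily close to $0$, near which $\Psi_*\sigma_1=\sigma_2$ for a bi-Lipschitz map $\Psi$ equal to the identity on $W$.
\end{theorem}

\begin{proof}
By Lemma \ref{change} we may assume that $\sigma_1=\sigma_2=\bar\sigma_1$ in $W$. The first medium is then smooth near $0$. Let $\gamma=\bar g_1-\bar g_2$ be the difference of the smooth metrics associated with $\bar\sigma_1,\bar\sigma_2$.

\step{Step 1. Tangent planes.} Suppose that $p_k\in\Gamma$, $p_k\to p$, $r_k\to0$, and that $(\Gamma-p_k)/r_k$ converges to a hyperplane $H$. We show that $\gamma(p)$ vanishes on $H\times H$.

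By \eqref{bounds} and the De Giorgi--Nash estimates, the kernels $r_k^{n-2}N_i(p_k+r_kx,p_k+r_ky)$ converge off the diagonal. The limit is the decaying fundamental solution for the conductivity equal to $\bar\sigma_1(p)$ on one side of $H$ and to $\bar\sigma_i(p)$ on the other. The two limits agree on $H\times H$. There they are convolution kernels with Fourier transform $1/(a_1+a_i)$, where
\[
a_i(\xi)^2=\det(g_i')\,(g_i')^{-1}\xi\cdot\xi
\]
and $g_i'$ is the restriction of $\bar g_i(p)$ to $H$. Thus $a_1=a_2$. Since $n\geq3$, this gives $g_1'=g_2'$.

In particular, $\gamma$ vanishes on the tangent plane at almost every point of $\Gamma$.

\step{Step 2. Smooth interfaces.} Suppose that some open piece of $\Gamma$ is a smooth hypersurface. Take small smooth domains in $D$ and in $W$ whose boundaries share a part $\Gamma'$ of this piece. Let $\Lambda_i$ and $\Lambda_0$ be their respective Dirichlet-to-Neumann maps. By the jump relation for the single layer potential and local boundary regularity, the operator on $\Gamma'$ with kernel $N_i$ is a right inverse of $\Lambda_0+\Lambda_i$ modulo smoothing operators. Hence $\Lambda_1$ and $\Lambda_2$ have the same full symbol on $\Gamma'$.

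For $n\geq3$ the full symbol determines the Taylor series of the metric at the boundary, in boundary normal coordinates \cite{LeU}. We change the second chart in $D$ by the map which matches these coordinates, and leave it unchanged in $W$. This is a bi-Lipschitz change, and after it $\sigma_2$ is smooth across $\Gamma'$.

\step{Step 3. Nowhere smooth interfaces.} In Steps 3 and 4 we suppose that no open piece of $\Gamma$ is smooth, and we prove that $\gamma=0$ on $\Gamma$.

Assume that $\gamma\neq0$ on an open piece. By Step 1 and continuity, $\gamma$ vanishes on some hyperplane at each point of this piece, so it is a product of two linear forms. Note that the conormal of $\Gamma$ cannot be almost everywhere parallel, on an open piece, to a smooth non-vanishing covector field. Otherwise $\nabla\varphi=A(x',\varphi)$ with $A$ smooth, and $\varphi$ would be smooth. It follows that $\gamma$ cannot have rank one on an open piece, since the conormal would then be parallel to a non-zero column of $\gamma$.

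So near some $p\in\Gamma$ we have $\gamma=\ell_+\ell_-$ on $\Gamma$, with independent covectors $\ell_\pm$. These are restrictions of smooth fields, because the positive and the negative eigenvalue of $\gamma$ are simple. The only hyperplanes on which $\gamma$ vanishes are the kernels of $\ell_\pm$. Hence the conormal is almost everywhere parallel to $\ell_+$ or to $\ell_-$, and both cases occur with positive measure in every open piece.

Slide a small ball in $\R^{n-1}$ from a density point of one case to a density point of the other. This gives $p_k\in\Gamma$, $p_k\to p$, and $r_k\to0$, such that each case occupies exactly half of $\{|x'-p_k'|<r_k\}$. Along a subsequence, $(D-p_k)/r_k$ converges to the epigraph $D_\infty$ of a Lipschitz function $\varphi_\infty$. Its gradient lies in the segment joining the slopes of $\ker\ell_\pm(p)$, and the mean of the gradient over the unit ball is the midpoint. If $\varphi_\infty$ were affine, Step 1 would give a third hyperplane on which $\gamma(p)$ vanishes. So $\varphi_\infty$ is not affine, and the conormals of $\partial D_\infty$ span the plane $\Pi$ generated by $\ell_\pm(p)$.

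\step{Step 4. Exclusion of two directions.} Put $S=\bar\sigma_1(p)-\bar\sigma_2(p)$. For $y\in W$ let $u=N_1(\cdot,y)$ and $v=N_2(\cdot,y)-u$. Near $p$, the function $v$ vanishes in $W$ and
\[
\dv(\bar\sigma_2\nabla v)=\dv\big(\chi_D(\bar\sigma_1-\bar\sigma_2)\nabla u\big).
\]
The field on the right is bounded, so $\nabla v$ is locally in $BMO$. It vanishes on a fixed fraction of every small ball centred on $\Gamma$, so the means of $|\nabla v|^2$ over such balls are bounded. A subsequence of $v(p_k+r_kx)/r_k$ therefore converges to a function $v_e\in H^1_{loc}(\R^n)$ with
\begin{equation}\label{limit}
\dv(\bar\sigma_2(p)\nabla v_e)=\dv(\chi_{D_\infty}Se),\qquad v_e=0\ \text{ off }D_\infty,\qquad|v_e(x)|\leq C|x|,
\end{equation}
where $e=\nabla u(p)$. These vectors $e$ span $\R^n$ as $y$ varies in $W$. Indeed, by unique continuation, a directional derivative of $N_1(\cdot,y)$ at $p$ cannot vanish for all $y\in W$. Hence \eqref{limit} has a solution depending linearly on $e\in\R^n$.

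Each $v_e$ is continuous, and is harmonic in $D_\infty$ after a linear change of variables. We claim that it does not change sign. Otherwise the functional
\[
\mathcal J(R)=R^{-4}\int_{B_R}\frac{|\nabla v_e^+|^2}{|x|^{n-2}}\int_{B_R}\frac{|\nabla v_e^-|^2}{|x|^{n-2}}
\]
is positive for large $R$, and it is bounded by the linear growth. By \cite{ACF}, $R\mathcal J'/\mathcal J\geq2(\alpha_++\alpha_--2)$, where $\alpha_\pm$ are the characteristic constants of the sets $\{\pm v_e>0\}$ on $\partial B_R$. These two sets are disjoint and both omit a fixed cone. The inequality of Friedland and Hayman \cite{FH} then gives $\alpha_++\alpha_-\geq2+c$ with $c>0$. So $\mathcal J$ is unbounded, and the claim follows.

Fix $x_0\in D_\infty$. If $v_e(x_0)=0$, the strong maximum principle gives $v_e=0$. Then \eqref{limit} shows that $Se$ is orthogonal to the conormals of $\partial D_\infty$, that is, $e\perp S\Pi$. This holds for all $e$ in a hyperplane, so $\dim S\Pi\leq1$.

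On the other hand, choose linear coordinates with $\ell_+(p)=dx_1$, $\ell_-(p)=dx_2$. The matrices $\bar g_i(p)$ differ only in the entries $(1,2)$ and $(2,1)$. Let $g''$ be their common lower $(n-2)\times(n-2)$ block, and let $\gamma_i$ be the $2\times2$ Schur complements. These have the same diagonal and are different, so they are not proportional. The restriction of the bilinear form $\bar\sigma_i(p)$ to $\Pi$ is $(\det g''\det\gamma_i)^{1/2}\gamma_i^{-1}$. We obtain two distinct positive definite $2\times2$ matrices with the same determinant, and their difference is therefore nondegenerate. Thus $\dim S\Pi=2$, a contradiction.

We have proved that $\gamma=0$ on $\Gamma$. A smooth function which vanishes on $\Gamma$ has zero gradient there, since otherwise a piece of $\Gamma$ would coincide with a smooth level set. By induction, $\gamma$ vanishes to infinite order on $\Gamma$. So $\sigma_2$ is smooth across $\Gamma$.

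\step{Step 5. Conclusion.} In both cases the two conductivities are now smooth near an open piece of $\Gamma$. Some point of this piece is touched by a ball contained in $W$, and Theorem \ref{smooth} gives a local isometry $\Psi$ near that point. Since $g_1=g_2$ in $W$, and $\Psi$ is the identity on an open subset, it is the identity on $W$ near the point. It therefore maps $D$ into $D$, and the relation $\Psi_*\sigma_1=\sigma_2$ persists when the original conductivity is restored in $W$.
\end{proof}

\section{Proof of the main result}

\begin{proof}[Proof of Theorem \ref{main}]
The sufficiency of the condition follows by a change of variables in the weak form of the Neumann problem. Assume conversely that $\mathcal N^\Sigma_{\sigma_1}=\mathcal N^\Sigma_{\sigma_2}$, and let $Z_1,Z_2$ be the sets of Definition \ref{pws}.

Near a point of $\Sigma\setminus(Z_1\cup Z_2)$ write $\Omega=\{x_n>\varphi(x')\}$. As in \cite{AdHG}, attach a small cylinder $D_0=\{|x'|<\rho_0,\ -\rho_1<x_n<\varphi(x')\}$. The interior $\Omega_0$ of $\overline\Omega\cup\overline{D_0}$ is a Lipschitz domain. Extend both conductivities by $I$ in $D_0$, and fix a non-zero $q\geq0$ in $C_0^\infty(D_0)$ and a ball $B_0\Subset D_0$. This defines two media.

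For $f\in C_0^\infty(B_0)$ we have
\begin{equation}\label{same}
N_1f=N_2f\qquad\text{on }\overline{D_0}\cup\Sigma .
\end{equation}
Indeed, the flux of $N_1f|_\Omega$ through $\partial\Omega$ has zero mean and compact support in $\Sigma$. By hypothesis, the solution for $\sigma_2$ with this flux equals $N_1f$ on $\Sigma$, after a constant is added. Extended by $N_1f$ in $D_0$, this solution is $N_2f$.

For each $i$ the functions $N_if$ separate the points of $\overline{\Omega_0}$. Otherwise $N_i(\cdot,x)-N_i(\cdot,y)$ would vanish in $B_0$ for some $x\neq y$. By Lemma \ref{ucp} it would vanish in $\Omega_0\setminus(Z_i\cup\{x,y\})$, contrary to \eqref{bounds}. Hence the closed relation
\[
N_1f(x)=N_2f(y)\qquad\text{for all }f\in C_0^\infty(B_0)
\]
is the graph of a homeomorphism $y=\Psi(x)$ between two compact subsets of $\overline{\Omega_0}$. By \eqref{same}, $\Psi$ is the identity on $\overline{D_0}\cup\Sigma$.

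Let $U$ be the set of points of $\Omega_0\setminus Z_1$ near which $\Psi$ is defined, is bi-Lipschitz onto an open subset of $\Omega_0\setminus Z_2$, and satisfies $\Psi_*\sigma_1=\sigma_2$. Let $W$ be the component of the open set $U$ which contains $D_0$. Thus $\partial W\cap U=\emptyset$. The roles of $W$ and $W'=\Psi(W)$ are symmetric.

For $y\in W$, the function $N_1(\cdot,y)-N_2(\Psi(\cdot),\Psi(y))$ solves the homogeneous equation in $W$ and vanishes in $B_0$. By Lemma \ref{ucp},
\begin{equation}\label{kernels}
N_1(x,y)=N_2(\Psi(x),\Psi(y))\qquad(x,y\in W).
\end{equation}
Together with \eqref{bounds}, this shows that $\Psi:\overline W\to\overline{W'}$ is bi-Lipschitz. In particular $Z=\overline W\cap(Z_1\cup\Psi^{-1}(Z_2))$ is closed and $\mathcal H^{n-1}$-null.

\begin{claim}\label{c1}
There is no $x\in\partial W\setminus Z$ such that both $x$ and $\Psi(x)$ lie in $\Omega_0$.
\end{claim}

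\noindent\textit{Proof of Claim \ref{c1}.} Suppose that $x$ is such a point. So are all points of $\partial W$ near $x$, and we shall find one which belongs to $U$. Let $\Gamma_1$ and $\Gamma_2$ be the graphs, possibly empty, given by Definition \ref{pws} near $x$ and $\Psi(x)$.

It suffices to find a bi-Lipschitz map $\Psi'$, on a connected neighbourhood of a nearby point of $\partial W$, with $\Psi'_*\sigma_1=\sigma_2$ and $\Psi'=\Psi$ on an open subset of $W$. Indeed, Lemma \ref{ucp} then gives $N_1f=N_2f\circ\Psi'$ for all $f$, so $\Psi=\Psi'$ on that neighbourhood.

Suppose first that some nearby point of $\partial W$ lies outside $\Gamma_1\cup\Psi^{-1}(\Gamma_2)$. Close to it there is a point of $\partial W$ touched by a small ball in $W$. By Lemma \ref{isometry}, the restriction of $\Psi$ to this ball extends to a local diffeomorphism, which we use as a chart of the second medium. By \eqref{kernels} the media agree on the ball, and Theorem \ref{smooth} provides $\Psi'$.

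Otherwise $\partial W\subset\Gamma_1\cup\Psi^{-1}(\Gamma_2)$ near $x$. After moving $x$, and exchanging the media if necessary, we have $\partial W\subset\Gamma_1$ near $x$. Each of the two local sides of $\Gamma_1$ is then contained in $W$ or disjoint from it. If both are contained in $W$, then $\Psi$ is bi-Lipschitz near $x$, and $x\in U$. So let exactly one side $O$ be contained in $W$; then $\partial W=\Gamma_1$ near $x$.

Moving $x$ again, we may assume that either $\Psi(x)\notin\Gamma_2$, or $\Psi(\Gamma_1)\subset\Gamma_2$ near $x$. In the second case, by invariance of domain, $\Psi(\Gamma_1)$ is a neighbourhood of $\Psi(x)$ in $\Gamma_2$, and $\Psi(O)$ lies locally on one side of $\Gamma_2$. In both cases Lemma \ref{isometry} extends $\Psi|_O$ to a local diffeomorphism, which we use as a chart. In this chart the media agree on $O$, and both conductivities are restrictions of smooth ones on the other side of $\Gamma_1$. Theorem \ref{interface} provides $\Psi'$. \hfill$\Box$

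\begin{claim}\label{c2}
$\partial W\cap\Omega_0\subset Z$.
\end{claim}

\noindent\textit{Proof of Claim \ref{c2}.} Suppose that $x\in\partial W\cap\Omega_0\setminus Z$. By Claim \ref{c1}, $\Psi(x)\in\partial\Omega_0$, and the points of $\partial W'\cap\Omega_0$ near $\Psi(x)$ belong to the null set $\Psi(Z)$. This set does not disconnect $\Omega_0$ locally, so $W'$ has full measure in $\Omega_0$ near $\Psi(x)$. If $\phi$ is smooth and supported near $x$, then $\phi\circ\Psi^{-1}$, extended by zero, is a test function for the second medium. Therefore
\[
\int_W\sigma_1\nabla N_1f\cdot\nabla\phi=0,\qquad\text{and so}\qquad\int_{\Omega_0\setminus W}\sigma_1\nabla N_1f\cdot\nabla\phi=0,
\]
for all $f\in C_0^\infty(B_0)$.

Let $v\in H^1(\Omega_0)$ solve $a_1(v,\eta)=\int_{\Omega_0\setminus W}\sigma_1\nabla\phi\cdot\nabla\eta$ for all $\eta$. Taking $\eta=N_1f$ shows that $v=0$ in $B_0$, and hence in $W$ by Lemma \ref{ucp}. Taking $\eta=v-\phi$ then gives $\nabla v=\chi_{\Omega_0\setminus W}\nabla\phi$. We let $\phi$ equal each coordinate function near $x$, and take the curl. It follows that $\chi_W$ is almost everywhere constant near $x$, so $\overline W$ is a neighbourhood of $x$. By invariance of domain $\Psi(x)\in\Omega_0$, a contradiction. \hfill$\Box$

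\medskip
Since $\Omega_0\setminus Z$ is connected, Claim \ref{c2} shows that it is contained in $W$. By symmetry, $W'$ also has full measure in $\Omega_0$. Thus $\Psi$ is a bi-Lipschitz homeomorphism of $\overline{\Omega_0}$, and $\Psi_*\sigma_1=\sigma_2$ almost everywhere. It is the identity on $\overline{D_0}\cup\Sigma$, so its restriction to $\overline\Omega$ is the required map.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Attach $D_0$ to the nowhere flat portion of $\Sigma$. Let $O$ be the interior of the fixed point set of $\Psi$ in $\Omega_0$, and suppose that $x\in\partial O\cap\Omega_0\setminus(Z_1\cup Z_2)$. An isometry between constant metrics on a domain is affine. So $x$ lies on an interface of one of the media, since otherwise $\Psi$ would be the identity near $x$.

Arguing as in Claim \ref{c1}, we may assume that $O$ is one side of $\Gamma_1$ near $x$, and that $\Gamma_2$ either misses $x$ or coincides with $\Gamma_1$ near $x$. On the other side of $\Gamma_1$ the map $\Psi$ is then affine. It fixes a piece of $\Gamma_1$, which lies in no hyperplane, so it is the identity. Thus $x\in O$, a contradiction. Hence $O$ is dense and $\sigma_1=\sigma_2$.
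\end{proof}

\begin{ex}
The map $\Psi$ in Theorem \ref{main} cannot be taken of class $C^1$, and the presence of a jump is not an invariant of the data. Let $0\in\Omega$, let $\phi\in C_0^\infty(\Omega)$ with $\phi(0)\neq0$, and put
\[
\Psi(x)=x+\delta\,\phi(x)\max(x_n,0)\,e_1 ,
\]
with $\delta\neq0$ small. The conductivity $\Psi_*I$ is piecewise smooth and jumps across $\{x_n=0\}$ near $0$. It has the same N-D map as the homogeneous conductivity $I$. This is a localized form of the shear used in \cite{AdHG}.
\end{ex}

\end{document}
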